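\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{assump}[equation]{Assumption}
\newtheorem{notation}[equation]{Notation}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Lie}[1]{\mathfrak{#1}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\complex}{\mathbb{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cover}[1]{\widetilde{#1}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}}

\begin{document}

\title[Compact forms with an invariant measure]
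{Compact Clifford-Klein forms of homogeneous spaces \\ with an invariant measure}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a connected, linear, semisimple Lie group, and let $H$ be a closed
subgroup, with finitely many components, such that $G/H$ carries a
$G$-invariant measure. We prove that if $G/H$ has a compact Clifford-Klein
form, or merely if some compact manifold is modelled on $G/H$, then the
identity component of~$H$ is the product of a semisimple group and a compact
torus. Hence the existence problem for compact forms with an invariant measure
has no non-reductive solution, in any rank. The main step, that $H$ has no
unipotent radical, holds with no restriction on the components of~$H$. It is
proved by holding the manifold fixed and deforming $H$ through a family of
conjugates, along which the volume is constant and yet tends to zero.
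\end{abstract}

\maketitle

\section{Introduction}

\begin{assump}
In all that follows, $G$ is a connected, linear, semisimple real Lie group, and
$H$ is a closed subgroup of~$G$, with identity component~$H^\circ$. German
letters denote Lie algebras. When we call an element $X$ of~$\Lie g$ nilpotent,
or speak of its eigenvalues, we refer to the operator $\ad X$ on~$\Lie g$.
Manifolds are smooth, connected, and without boundary.
\end{assump}

\begin{defn} \label{modelled}
\
\begin{itemize}
\item A \emph{compact Clifford-Klein form} of $G/H$ is a compact quotient
$\Gamma\backslash G/H$, where $\Gamma$ is a discrete subgroup of~$G$ whose
action on $G/H$ is proper.
\item A manifold $M$, with universal cover $\cover M$, is \emph{modelled on}
$G/H$ if there are a homomorphism $\rho\colon \pi_1(M)\to G$ and a
$\rho$-equivariant local diffeomorphism $f\colon \cover M\to G/H$.
\end{itemize}
If $G/H$ has a compact Clifford-Klein form, then some compact manifold is
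modelled on $G/H$ (see~\ref{covers}). The second condition is weaker a priori,
because $f$ need not be a covering map.
\end{defn}

Most work on the existence of compact forms assumes that $G/H$ is of
\emph{reductive type}, which means that $H$ has finitely many components and
$H^\circ$ is invariant under a Cartan involution of~$G$. (See \cite{Kobayashi}
for the foundations, and \cite{KMT,KasselTholozan} for recent progress.) Every
space of reductive type has an invariant measure, but so do many others. We
settle the existence problem for those others: when $H$ has finitely many
components, none of them has a compact form (see~\ref{main}). This also gives an
obstruction for certain spaces that have no invariant measure
(see~\ref{comparison}).

Non-reductive spaces with compact forms do exist. Oh and Witte
\cite[Thm.~1.5]{OhWitte} deformed a co-compact solvable subgroup of $\SU(1,m)$
to a family of subgroups $H_B$ of $\SO(2,2m)$, and showed that one fixed lattice
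of $\SO(1,2m)$ yields a compact form of every $\SO(2,2m)/H_B$. The groups $H_B$
are not unimodular, so these spaces have no invariant measure. Their
classification shows that, for connected subgroups of $\SO(2,n)$ and
$\SL(3,\real)$, no non-reductive example has one. The following theorem shows
that this is a feature of all semisimple groups, and that it does not depend on
completeness.

\begin{thm} \label{main}
Assume that $G/H$ has a $G$-invariant measure, and that some compact manifold is
modelled on $G/H$. Let $\Lie z$ be the center of~$\Lie h$. Then
\begin{enumerate}
\item \label{main-radical}
$\Lie h$ is the direct sum of $\Lie z$ and a semisimple ideal, and no nonzero
element of $\Lie z$ is nilpotent;
\item \label{main-imaginary}
all eigenvalues of all elements of $\Lie z$ are purely imaginary; and
\item \label{main-reductive}
if $H$ has finitely many components, then $H^\circ$ is the almost direct product
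of a connected semisimple group and a compact torus, so $G/H$ is of reductive
type.
\end{enumerate}
\end{thm}

Several special cases were known. Benoist and Labourie \cite{BenoistLabourie},
who studied compact manifolds modelled on spaces with an invariant volume,
excluded the case where the center of~$H$ contains a nontrivial hyperbolic
element. An argument of Zimmer \cite[Prop.~2.1]{Zimmer} excludes Clifford-Klein
forms when the normalizer of~$H$ does not preserve the Haar measure of~$H$ (see
\cite[Lem.~6.6]{OhWitte}). One-parameter subgroups of simple groups are treated
in \cite[Prop.~3.7]{OhWitte}, and subgroups of $\SU(2,n)$ in \cite{IozziWitte}.
Morita \cite{Morita} gave a general criterion in terms of relative Lie algebra
cohomology, and verified it for some families of non-reductive spaces, such as
the non-semisimple adjoint orbits. Kassel and Tholozan \cite{KasselTholozan}
proved that $H$ must be undistorted in~$G$ if $G/H$ has a compact Clifford-Klein
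form. This rules out unipotent subgroups, but an undistorted subgroup may well
have a unipotent radical. To our knowledge, the general case had remained open.
The new content of Theorem~\ref{main} is conclusion~(\ref{main-radical}). Given
that, the other two conclusions follow from a slight extension of the theorem of
Benoist and Labourie.

The invariant measure is often automatic.

\begin{cor} \label{automatic}
Assume that $H$ is connected, and is not the almost direct product of a
semisimple group and a compact torus. No compact manifold is modelled on $G/H$
if either
\begin{enumerate}
\item $G/H$ has a $G$-invariant pseudo-Riemannian metric or symplectic form; or
\item $H$ has no nontrivial continuous homomorphism to~$\real$; or
\item $H$ is nilpotent.
\end{enumerate}
\end{cor}

Kobayashi has conjectured that a space of reductive type has a compact
Clifford-Klein form only if some reductive subgroup of~$G$ acts on it properly
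and co-compactly (see \cite[Conj.~1.2]{KMT}). By Theorem~\ref{main}, his
conjecture is equivalent to the same assertion for all spaces with an invariant
measure whose isotropy group has finitely many components.

The next corollary does not require $H$ to be unimodular. We write $d(H)$ for
the codimension in~$H$ of a maximal compact subgroup.

\begin{cor} \label{comparison}
Assume that $G$ is almost simple. Let $H$ and $H'$ be closed, connected subgroups
of~$G$, such that $d(H')\ge d(H)$ and $H'\subset CHC$ for some compact subset $C$
of~$G$. If $H'$ is unimodular, and is not the almost direct product of a
semisimple group and a compact torus, then $G/H$ has no compact Clifford-Klein
form.
\end{cor}

Our proof joins two ideas from \cite{OhWitte}. The first is that the subgroup
$H$ can be deformed while the discrete group stays where it is. The second,
which is used in \cite[\S6]{OhWitte}, is to place $H$ in a parabolic subgroup by
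a theorem of Borel and Tits, and to change the volume by means of a split torus
$\{a_t\}$ of that parabolic subgroup. There, a classification of the subgroups
of $\SO(2,n)$ guarantees that the torus normalizes~$H$. In general, no such
torus exists (see~\ref{small-normalizer}). We therefore allow $a_t$ to move $H$
through the conjugates $a_tHa_{-t}$, and keep the holonomy~$\rho$ fixed. The
total volume does not change under this deformation, by Stokes' Theorem, while
the volume form tends to zero. Stokes' Theorem plays a similar role in
\cite{BenoistLabourie}, \cite{GoldmanHirsch}, and~\cite{Morita}.

We do not classify the spaces that have no invariant measure, and we do not
treat noncompact forms of finite volume (see~\ref{finvol}).

Section~\ref{prelims} fixes notation for invariant forms and parabolic
subgroups. Section~\ref{general} contains general results on equivariant maps to
$G/H$, including the deformation argument. Theorem~\ref{main} and
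Corollary~\ref{automatic} are proved in Section~\ref{nonexistence}.
Section~\ref{nomeasure} proves Corollary~\ref{comparison} and discusses the
hypotheses. The appendix proves the version of the Benoist--Labourie theorem
that we need.

\section{Invariant forms and parabolic subgroups} \label{prelims}

\begin{notation} \label{forms}
Fix a nonzero left-invariant form $\Omega$ of top degree on~$G$. Because $G$ is
connected and semisimple, $\Omega$ is also right invariant. For
$c=Y_1\wedge\dots\wedge Y_k\in\bigwedge^k\Lie g$, let $\Omega_c$ be the
left-invariant form
$$\Omega_c=\Omega(Y_1,\dots,Y_k,\,\cdot\,,\dots,\,\cdot\,),$$
and extend this definition linearly to all of $\bigwedge^k\Lie g$. Write $R_g$
for right translation by $g\in G$. For $A\in\Lie g$, write $\iota_A$ and
$\mathcal L_A$ for the contraction and the Lie derivative along the
left-invariant vector field~$A$. Since $\Ad g$ preserves~$\Omega$, we have
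\begin{equation} \label{rules}
R_g^*\Omega_c=\Omega_{(\Ad g)c},\qquad
\mathcal L_A\Omega_c=\Omega_{(\ad A)c},\qquad
\iota_A\Omega_c=\Omega_{c\wedge A}.
\end{equation}
\end{notation}

\begin{notation} \label{volume}
Let $y$ be a nonzero element of the line $\bigwedge^{\dim\Lie h}\Lie h$. The
space $G/H$ has an invariant measure if and only if $H$ is unimodular
\cite[Lem.~1.4]{Raghunathan}, that is, if and only if $(\Ad h)y=\pm y$ for all
$h\in H$. We say that $H$ is \emph{strictly unimodular} if the sign is always~$+$.

In that case, \eqref{rules} shows that $\Omega_y$ is right $H$-invariant, and is
annihilated by $\iota_Y$ for every $Y\in\Lie h$. Hence $\Omega_y$ is the pullback
of a $G$-invariant, nowhere vanishing form of top degree on $G/H$. We denote this
form by~$\omega$.
\end{notation}

\begin{notation}[{see \cite[\S VII.7]{Knapp}}] \label{parabolic}
If $P$ is a parabolic subgroup of~$G$, we write $P=L\ltimes N$, where $L$ is a
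Levi subgroup and $N$ is the unipotent radical. The exponential map is a
diffeomorphism from $\Lie n$ to~$N$, and the natural map $N\to P/L$ is a
diffeomorphism. There is an element $Z$ of $\Lie l$ that is centralized by~$L$,
such that $\ad Z$ is diagonalizable on~$\Lie n$ with negative real eigenvalues.
Let $a_t=\exp(tZ)$. Then $a_t$ is central in~$L$, and, as $t\to+\infty$,
\begin{equation} \label{contract}
\text{$\Ad a_t$ remains bounded on $\Lie p$, and tends to $0$ on $\Lie n$.}
\end{equation}
\end{notation}

The following result is obtained by applying \cite[Prop.~3.1]{BorelTits} to the
unipotent $\real$-subgroup with Lie algebra $\Lie u_\complex$ in the adjoint group
of~$\Lie g_\complex$.

\begin{thm}[Borel--Tits] \label{BT}
If $\Lie u$ is a subalgebra of $\Lie g$ that consists of nilpotent elements, then
there is a parabolic subgroup $P=L\ltimes N$ of~$G$, such that
$\Lie u\subset\Lie n$ and $N_G(\Lie u)\subset P$.
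\end{thm}

\begin{lem} \label{nilradical}
Let $\Lie r$ be the solvable radical of~$\Lie h$, and let $\Lie u$ be the set of
nilpotent elements of~$\Lie r$.
\begin{enumerate}
\item \label{nilradical-normal}
$\Lie u$ is a subalgebra that is normalized by~$H$.
\item \label{nilradical-zero}
If $\Lie u=0$, then conclusion~\textup{(\ref{main-radical})} of
Theorem~\ref{main} holds.
\end{enumerate}
\end{lem}

\begin{proof}
By Lie's Theorem, $\ad\Lie r$ is upper triangular in some basis
of~$\Lie g_\complex$. Then $\Lie u$ consists of the elements of~$\Lie r$ whose
diagonal entries are all~$0$, so it is a subalgebra. For $h\in H$, the
automorphism $\Ad h$ preserves both $\Lie r$ and the set of nilpotent elements.
This proves~(\ref{nilradical-normal}).

The elements of $[\Lie h,\Lie r]$ act nilpotently in every finite-dimensional
representation of~$\Lie h$ \cite[Ch.~I, \S5.3, Thm.~1]{Bourbaki}, so
$[\Lie h,\Lie r]\subset\Lie u$. If $\Lie u=0$, it follows that $\Lie r$ is the
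center of~$\Lie h$. The Levi decomposition now gives~(\ref{nilradical-zero}).
\end{proof}

\section{General results on equivariant maps to $G/H$} \label{general}

We start with two standard lemmas.

\begin{lem} \label{covers}
\
\begin{enumerate}
\item \label{covers-CK}
If $G/H$ has a compact Clifford-Klein form, then some compact manifold is
modelled on $G/H$.
\item \label{covers-index}
If $M$ is modelled on $G/H$, and $H_1$ is an open subgroup of finite index
in~$H$, then some finite cover of~$M$ is modelled on $G/H_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{covers-CK}) A discrete group that acts properly and co-compactly on a
connected manifold is finitely generated. By Selberg's Lemma, we may therefore
assume that $\Gamma$ is torsion free. It then acts freely, and
$\Gamma\backslash G/H$ is the required manifold.

(\ref{covers-index}) Pull back the finite covering $G/H_1\to G/H$ by~$f$. The
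result is a finite union of copies of~$\cover M$, and $\pi_1(M)$ permutes them.
One copy defines a lift $\cover M\to G/H_1$ of~$f$. This lift is equivariant
under the stabilizer of that copy, which has finite index in $\pi_1(M)$.
\end{proof}

\begin{notation} \label{descend}
For the rest of this section, $M$ is any manifold, $\rho\colon\pi_1(M)\to G$ is
any homomorphism, and ``equivariant'' means $\rho$-equivariant. If $F$ is a
smooth, equivariant map from $\cover M$ to a homogeneous space of~$G$, and $\eta$
is a $G$-invariant form on that space, then $F^*\eta$ is invariant under
$\pi_1(M)$. We regard it as a form on~$M$.
\end{notation}

\begin{lem} \label{lift}
Let $H_1\subset H_2$ be closed subgroups of~$G$, such that $H_2/H_1$ is
diffeomorphic to a Euclidean space. Then every smooth, equivariant map
$F\colon\cover M\to G/H_2$ lifts to a smooth, equivariant map
$\cover M\to G/H_1$.
\end{lem}

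\begin{proof}
Pull back the bundle $G/H_1\to G/H_2$ by~$F$, and divide by $\pi_1(M)$. This
gives a smooth bundle over~$M$ with fiber $H_2/H_1$, whose smooth sections
correspond to the desired lifts. A bundle whose fiber is a Euclidean space has a
smooth section \cite[\S\S6.7 and 12.2]{Steenrod}.
\end{proof}

The following theorem is the heart of the paper.

\begin{thm} \label{deform}
Assume that $H$ is strictly unimodular, and that there is a parabolic subgroup
$P=L\ltimes N$ of~$G$, such that
$$H\subset P \qquad\text{and}\qquad \Lie h\cap\Lie n\neq0 .$$
Then, for every smooth, equivariant map $F\colon\cover M\to G/H$, the form
$F^*\omega$ is exact on~$M$.
\end{thm}

\begin{proof}
Let $a_t$ be as in Notation~\ref{parabolic}.

\step{1}{We construct an equivariant deformation $F_t$ of~$F$.}
Since $H\subset P$, we may compose $F$ with the projection $G/H\to G/P$. By
Lemma~\ref{lift}, the composition lifts to a smooth, equivariant map
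$$\ell\colon\cover M\to G/L .$$
Because $a_t$ is central in~$L$, the formula $\alpha_t(gL)=g\,a_t\,g^{-1}$ gives
a well-defined map $\alpha_t\colon G/L\to G$. It satisfies
$\alpha_t(gx)=g\,\alpha_t(x)\,g^{-1}$, for $g\in G$ and $x\in G/L$. Define
$$F_t(p)=\alpha_t\bigl(\ell(p)\bigr)\cdot F(p)\in G/H .$$
This is smooth in $(p,t)$, and $F_0=F$. For $\gamma\in\pi_1(M)$, we have
$$F_t(\gamma p)=\rho(\gamma)\,\alpha_t\bigl(\ell(p)\bigr)\,\rho(\gamma)^{-1}
\cdot\rho(\gamma)F(p)=\rho(\gamma)F_t(p),$$
so $F_t$ is equivariant.

\step{2}{The cohomology class of $F_t^*\omega$ does not depend on~$t$.}
The form $\omega$ is closed, being of top degree on $G/H$. Its pullback under
$(p,t)\mapsto F_t(p)$ is therefore a closed form on $M\times\real$. The
restrictions of a closed form to the slices $M\times\{t\}$ are all cohomologous.

\step{3}{As $t\to+\infty$, the form $F_t^*\omega$ tends to~$0$, uniformly on
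compact subsets of~$M$.}
The assertion is local. Let $O$ be an open subset of~$\cover M$, small enough
that there is a smooth map $\sigma\colon O\to G$ with $F(p)=\sigma(p)H$. The
cosets $\ell(p)$ and $\sigma(p)H$ have the same image in $G/P$, so
$\sigma(p)^{-1}\ell(p)\in P/L$. Hence there is a smooth map $Y\colon O\to\Lie n$,
such that
$$\ell(p)=\sigma(p)\exp\bigl(Y(p)\bigr)L .$$
Suppressing the argument~$p$, we obtain
$$F_t=\sigma\exp(Y)\,a_t\exp(-Y)\,H=\sigma_t\,a_t\,H,
\qquad\text{where}\quad
\sigma_t=\sigma\exp(Y)\exp\bigl(-(\Ad a_t)Y\bigr).$$
The pullback of $\omega$ under the map $g\mapsto ga_tH$ is $R_{a_t}^*\Omega_y$.
Thus, by~\eqref{rules},
\begin{equation} \label{key}
F_t^*\omega=\sigma_t^*\,\Omega_{(\Ad a_t)y} \qquad\text{on } O .
\end{equation}

By~\eqref{contract}, the map $(\Ad a_t)Y$ and its first derivatives tend to~$0$,
uniformly on compact subsets of~$O$. So $\sigma_t$ converges to $\sigma\exp(Y)$
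in the $C^1$ topology on compact sets. In particular, the $\Lie g$-valued form
$\sigma_t^{-1}d\sigma_t$ remains bounded on compact sets.

Since $\Lie h\cap\Lie n\ne0$, we can write $y=Y_1\wedge\dots\wedge Y_m$, where
$Y_1\in\Lie n$ and $Y_2,\dots,Y_m\in\Lie h\subset\Lie p$. By~\eqref{contract}
again, $(\Ad a_t)Y_1$ tends to~$0$, and each $(\Ad a_t)Y_j$ remains bounded.
Therefore $(\Ad a_t)y\to0$. The right side of~\eqref{key} is obtained by
evaluating $\Omega$ on $(\Ad a_t)y$ and on values of $\sigma_t^{-1}d\sigma_t$, so
it tends to~$0$, uniformly on compact subsets of~$O$.

\step{4}{Conclusion.}
Let $c$ be a smooth singular cycle in~$M$ of dimension $\dim G/H$. From Steps~2
and~3, we have
$$\int_c F^*\omega=\lim_{t\to+\infty}\int_cF_t^*\omega=0 .$$
Thus all periods of $F^*\omega$ vanish, and de Rham's Theorem implies that it is
exact.
\end{proof}

\begin{rem} \label{small-normalizer}
If $a_t$ normalizes~$H$, then $y$ is an eigenvector of $\Ad a_t$, and the proof
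amounts to the normalizer argument mentioned in the introduction. In general, we
only know that $y$ is an unstable vector, in the sense of invariant theory
(cf.~\cite{Kempf}).

Here is a subgroup to which the normalizer argument does not apply. Let
$G=\SL(5,\real)$, let $J$ be a nilpotent Jordan block of size~$5$, and let
$\Lie h$ be the abelian subalgebra spanned by $J$ and $J^2+J^4$. If $g$
normalizes~$\Lie h$, then $gJg^{-1}=aJ+b(J^2+J^4)$ with $a\ne0$, so
$$g(J^2+J^4)g^{-1}=a^2J^2+2ab\,J^3+(a^4+b^2)J^4 .$$
This lies in $\Lie h$ only if $b=0$ and $a=\pm1$. So the normalizer preserves the
Haar measure of $H=\exp\Lie h$.
\end{rem}

\section{Non-existence results for spaces with an invariant measure}
\label{nonexistence}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
Let $M$ be a compact manifold modelled on $G/H$, with $\rho$ and $f$ as in
Definition~\ref{modelled}. The conclusions concern only~$H^\circ$. So
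Lemma~\ref{covers}(\ref{covers-index}) allows us to replace $H$ by an open
subgroup of finite index whenever it is convenient. In particular, we may assume
that $H$ is strictly unimodular. Since $f$ is a local diffeomorphism,
$f^*\omega$ is a nowhere vanishing form of top degree on the compact
manifold~$M$. By Stokes' Theorem,
\begin{equation} \label{notexact}
\text{$f^*\omega$ is not exact on $M$.}
\end{equation}

(\ref{main-radical}) Let $\Lie u$ be as in Lemma~\ref{nilradical}, and suppose
that $\Lie u\neq0$. Theorem~\ref{BT} provides a parabolic subgroup
$P=L\ltimes N$ with
$$0\ne\Lie u\subset\Lie h\cap\Lie n
\qquad\text{and}\qquad H\subset N_G(\Lie u)\subset P .$$
Then Theorem~\ref{deform} contradicts~\eqref{notexact}. So $\Lie u=0$, and
Lemma~\ref{nilradical}(\ref{nilradical-zero}) applies.

(\ref{main-imaginary}) Consider the finitely many generalized weights
$\lambda\colon\Lie z\to\complex$ of the abelian algebra~$\Lie z$
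on~$\Lie g_\complex$. An element of~$\Lie z$ on which they all vanish is
nilpotent, and hence is~$0$, by~(\ref{main-radical}). So the weights separate the
points of~$\Lie z$. The group $H$ normalizes~$\Lie z$ and permutes the weights.
After passing to the kernel of this permutation action, we may therefore assume
that $H$ centralizes~$\Lie z$.

Suppose that some $X\in\Lie z$ has an eigenvalue that is not purely imaginary.
Because $\ad X$ has trace~$0$, it has an eigenvalue with positive real part. Let
$\Lie g^+$ be the subspace of~$\Lie g$ whose complexification is the sum of the
generalized eigenspaces for all such eigenvalues. It is invariant under $\Ad H$,
so
$$\theta(h)=\log\bigl|\det\bigl((\Ad h)|_{\Lie g^+}\bigr)\bigr|$$
defines a continuous homomorphism $\theta\colon H\to\real$. We have
$d\theta(X)=\operatorname{trace}\bigl((\ad X)|_{\Lie g^+}\bigr)>0$, so
Proposition~\ref{BL} contradicts~\eqref{notexact}.

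(\ref{main-reductive}) We may assume that $H$ is connected.
By~(\ref{main-radical}), we have $H=ST$, where $S$ is a connected, semisimple,
normal subgroup, and $T$ is the identity component of the center of~$H$. Since
$G$ is linear, $S$ is closed and has finite center \cite[Prop.~7.9]{Knapp}, so
$S\cap T$ is finite.

Suppose that $T$ is not compact. Then $H/S\cong T/(S\cap T)$ is a noncompact,
connected, abelian Lie group, so there is a nontrivial continuous homomorphism
$\theta\colon H\to\real$ that is trivial on~$S$. Some $X\in\Lie z$ satisfies
$d\theta(X)\ne0$, and Proposition~\ref{BL} again contradicts~\eqref{notexact}.
Therefore $T$ is a compact torus.

It follows that $H$ is the identity component of a reductive real algebraic
group. A theorem of Mostow \cite{Mostow} now implies that $H$ is invariant under
a Cartan involution of~$G$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{automatic}}]
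By Theorem~\ref{main}(\ref{main-reductive}), it is enough to see that $G/H$ has
an invariant measure. An invariant metric or symplectic form determines one. If
$H$ has no nontrivial homomorphism to~$\real$, then its modular function is
trivial. Finally, connected nilpotent Lie groups are unimodular.
\end{proof}

\begin{rem}
Theorem~\ref{deform} does not require $F$ to be a local diffeomorphism, so it
also applies to foliations. Suppose that $H$ is strictly unimodular, and that its
radical contains a nontrivial connected unipotent subgroup. If a foliation is
defined by an equivariant submersion $\cover M\to G/H$, then its transverse
volume form is exact. Hence the foliation has no closed transversal of
complementary dimension.
\end{rem}

\section{Homogeneous spaces without an invariant measure} \label{nomeasure}

We use the following comparison theorem, which extends a result of Kobayashi to
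non-reductive subgroups.

\begin{thm}[{\cite[Thm.~3.4]{OhWitte}}] \label{OW}
Assume that $G$ is almost simple. Let $H$ and $H'$ be closed, connected subgroups
of~$G$, with $H'\subset CHC$ for some compact set~$C$. If $G/H$ has a compact
Clifford-Klein form, then $d(H')\le d(H)$. If equality holds, then $G/H'$ has a
compact Clifford-Klein form as well.
\end{thm}

\begin{proof}[{\bf Proof of Corollary~\ref{comparison}}]
Suppose that $G/H$ has a compact Clifford-Klein form. Since $d(H')\ge d(H)$,
Theorem~\ref{OW} shows that $G/H'$ has one too. By
Lemma~\ref{covers}(\ref{covers-CK}), some compact manifold is modelled on $G/H'$.
This contradicts Theorem~\ref{main}(\ref{main-reductive}).
\end{proof}

For example, take $H'$ to be any connected, unimodular subgroup with a nontrivial
unipotent radical. The corollary applies to every closed, connected, co-compact
subgroup $H$ of~$H'$, and such a subgroup is typically not unimodular.

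\begin{rem}
Neither of the two main hypotheses of Theorem~\ref{main} can be removed.
\begin{enumerate}
\item The subgroups $H_B$ of \cite{OhWitte}, and the proper parabolic subgroups
of~$G$, show that the invariant measure is needed.
\item To see that $G$ must be assumed semisimple, let $U$ be a nontrivial,
connected, unipotent subgroup of $\SL(n,\real)$. The homogeneous space
$(U\ltimes\real^n)/U=\real^n$ has an invariant measure, and the torus
$\real^n/\mathbb Z^n$ is a compact Clifford-Klein form of it.
\end{enumerate}
\end{rem}

\begin{rem} \label{finvol}
On a noncompact manifold, every form of top degree is exact. So our argument says
nothing about noncompact Clifford-Klein forms of finite volume, and we do not
know whether Theorem~\ref{main} holds for them. For $G=\SO(2,n)$, see
\cite[Thm.~6.2]{OhWitte}.
\end{rem}

\appendix

\section{A short proof of a theorem of Benoist and Labourie}

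The following proposition is essentially due to Benoist and Labourie
\cite{BenoistLabourie}. We need it for a central element $X$ that may not be
semisimple, and for groups $H$ that may not be connected, so we give a direct
proof. We keep Notation~\ref{descend}.

\begin{prop} \label{BL}
Assume that $H$ is strictly unimodular. Suppose that there are a continuous
homomorphism $\theta\colon H\to\real$ and an element $X$ of~$\Lie h$ that is
fixed by $\Ad H$, such that $d\theta(X)\ne0$. Then, for every smooth, equivariant
map $F\colon\cover M\to G/H$, the form $F^*\omega$ is exact on~$M$.
\end{prop}

\begin{proof}
Let $H_1=\ker\theta$, so $H/H_1\cong\real$ and $\Lie h=\Lie h_1\oplus\real X$.
Choose a basis $Y_1,\dots,Y_k$ of~$\Lie h_1$, let $z=Y_1\wedge\dots\wedge Y_k$,
and normalize $y$ so that $y=z\wedge X$. The group $\Ad H$ preserves~$\Lie h_1$
and fixes both $X$ and~$y$, so it fixes~$z$. Thus $\Omega_z$ is the pullback of a
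form of top degree on $G/H_1$, and therefore $d\Omega_z=0$.

Let $(e_i)$ and $(e^i)$ be bases of~$\Lie g$ that are dual with respect to the
Killing form. Put
$$A_i=[e_i,X],\qquad B_i=e^i,\qquad w=\sum_iA_i\wedge B_i .$$
Every automorphism of $\Lie g$ that fixes~$X$ also fixes~$w$, so $w$ is fixed by
$\Ad H$. The Casimir operator of the Killing form is the identity on~$\Lie g$, so
\begin{equation} \label{casimir}
\sum_i[B_i,A_i]=X .
\end{equation}

Let $\eta=\Omega_{z\wedge w}=\sum_i\iota_{B_i}\iota_{A_i}\Omega_z$.
By~\eqref{rules}, the form $\eta$ is right $H_1$-invariant, and is annihilated by
$\iota_Y$ for every $Y\in\Lie h_1$. So it descends to a $G$-invariant form on
$G/H_1$. We claim that $d\eta=\Omega_y$.

Since $d\Omega_z=0$, Cartan's formulas give
$$d\,\iota_B\iota_A\Omega_z
=\iota_{[B,A]}\Omega_z+\iota_A\mathcal L_B\Omega_z-\iota_B\mathcal L_A\Omega_z
\qquad\text{for } A,B\in\Lie g .$$
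Summing over~$i$, and using \eqref{rules} and~\eqref{casimir}, we find that
$d\eta=\Omega_y+\Omega_v$, where
$$v=\sum_i\Bigl(\bigl((\ad B_i)z\bigr)\wedge A_i
-\bigl((\ad A_i)z\bigr)\wedge B_i\Bigr).$$
Let $z_j$ be the product obtained from $z$ by omitting~$Y_j$. Then
$(\ad A)z=\sum_j(-1)^{k-j}z_j\wedge[A,Y_j]$, so
$$v=\sum_j(-1)^{k-j}z_j\wedge\sum_i\Bigl(A_i\wedge[Y_j,B_i]+[Y_j,A_i]\wedge B_i\Bigr)
=\sum_j(-1)^{k-j}z_j\wedge(\ad Y_j)w .$$
This is~$0$, because $w$ is fixed by $\Ad H$. The claim follows.

We have shown that the pullback of $\omega$ to $G/H_1$ is $d\eta$. By
Lemma~\ref{lift}, the map $F$ lifts to a smooth, equivariant map
$F_1\colon\cover M\to G/H_1$. Then $F^*\omega=d(F_1^*\eta)$, and $F_1^*\eta$ is a
form on~$M$.
\end{proof}

\end{document}
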